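# Power savings for linear equations in primes, and the $L^1$ norm of the exponential sum over primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Gowers norm of the Möbius function on $[1,N]$ is $O(N^{-c})$. We deduce the Hardy–Littlewood asymptotic, with a power-saving error term, for every system of linear forms of finite complexity. We also prove that $\int_0^1|\sum_{n\le N}\Lambda(n)e(n\theta)|\,d\theta\asymp\sqrt{N\log N}$, the order of magnitude conjectured by Vaughan. The new tool is an elementary inequality, with polynomial bounds, which lowers the degree of the Gowers norm of a Dirichlet convolution. The arithmetic input is the recently established zero-free half-plane for Dirichlet $L$-functions. The results were not previously known even under the generalized Riemann hypothesis.

## 1. Introduction

In [GT06], Green and Tao studied the $L^p$ norms of exponential sums over primes and prime tuples for $p>2$, and used them to find three-term progressions in sets of primes. We address two basic questions that lie beyond the reach of that theory. How accurately can one count longer progressions, and general linear patterns, in the primes? And how large are the $L^p$ norms when $p<2$?

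### Previous results

**Linear patterns.** Green, Tao and Ziegler [GT10, GT12, GTZ] proved the Hardy–Littlewood asymptotic for all systems of finite complexity, with relative error $o(1)$. Tao and Teräväinen [TT] obtained the error $(\log\log N)^{-c}$, and raised the possibility of polynomial bounds for the underlying Gowers norms.

The best known error is $O_A((\log N)^{-A})$, due to Leng [L], using the inverse theorem of Leng, Sah and Sawhney [LSS]. When exceptional zeros are accounted for, this method saves $\exp(-(\log N)^c)$ in the Gowers norms; see [T] for a recent short interval version. The inverse theorem has quasipolynomial losses, so the method gives no power saving even under the generalized Riemann hypothesis (GRH). To my knowledge, no power saving was known under GRH for the $U^3$ norm of $\mu$ or for the number of four-term progressions of primes.

**The $L^1$ norm.** Put $S(\theta)=\sum_{n\le N}\Lambda(n)e(n\theta)$. The best known bounds are
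$$\sqrt N\ll\|S\|_1\le\sqrt{(\tfrac12+o(1))N\log N},$$
due to Vaughan [V] and Goldston [G] respectively. Vaughan suggested that $\|S\|_1\sim c\sqrt{N\log N}$. The estimate $\|S\|_1\gg\sqrt{N\log N}$ is stated as "Vaughan's lower bound conjecture" in [CHHL].

### The arithmetic input

We use the following estimate: for some $0<c_0\le 1/2$,
$$\sup_\theta\Big|\sum_{n\le N}\mu(n)e(n\theta)\Big|\ll N^{1-c_0}.\tag{H}$$
By Baker and Harman [BH], (H) holds if there is $a<1$ such that no Dirichlet $L$-function vanishes in $\Re s>a$. This is proved, with $a=7/8$, in the 2026 preprint [O]. We use [O] only through (H). Theorems 1–3 are deduced from (H), and Theorem 4 is independent of it.

### New results

Write $[N]=\{1,\dots,\lfloor N\rfloor\}$. For finitely supported $f:\mathbb Z\to\mathbb C$ put $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For $h\in\mathbb Z^k$ put $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_k}$. Define
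$$\|f\|_{U^k}^{2^k}=\sum_{x\in\mathbb Z,\ h\in\mathbb Z^k}\Delta_hf(x),\qquad \|f\|_{k,N}=N^{-(k+1)/2^k}\|f\|_{U^k}.$$
Thus $\|f1_{[N]}\|_{k,N}$ is comparable to the usual norm $\|f\|_{U^k[N]}$. Let
$$\Lambda_R(n)=\sum_{j\mid n,\ j\le R}\mu(j)\log(R/j)$$
be the Selberg–Goldston–Yıldırım weight.

**Theorem 1.** For every $k\ge2$ there is $c_k>0$ such that
$$\|\mu1_{[N]}\|_{k,N}\ll_k N^{-c_k}$$
and, for $2\le R\le N$ and $\varepsilon>0$,
$$\|(\Lambda-\Lambda_R)1_{[N]}\|_{k,N}\ll_{k,\varepsilon}N^\varepsilon R^{-c_k}.$$

**Theorem 2.** For $d,t\ge2$ there is $c=c(d,t)>0$ with the following property. Let $1\le L\le N^c$. Let $\psi_1,\dots,\psi_t:\mathbb Z^d\to\mathbb Z$ be affine forms with $|\psi_i(0)|\le LN$, whose linear parts are pairwise linearly independent and have coefficients bounded by $L$. Then for every convex $K\subset[-N,N]^d$,
$$\sum_{n\in K\cap\mathbb Z^d}\prod_{i=1}^t\Lambda(\psi_i(n))=\beta_\infty\prod_p\beta_p+O_{d,t}(N^{d-c}),$$
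where
$$\beta_\infty=\operatorname{vol}\{x\in K:\psi_i(x)>0\text{ for all }i\},\qquad \beta_p=\mathbb E_{n\in\mathbb F_p^d}\prod_{i=1}^t\frac p{p-1}1_{p\nmid\psi_i(n)}.$$

For example, for every $k\ge3$, with $\mathfrak S_k>0$ the usual singular series,
$$\sum_{\substack{n,r\ge1\\ n+(k-1)r\le N}}\Lambda(n)\Lambda(n+r)\cdots\Lambda(n+(k-1)r)=\frac{\mathfrak S_k}{2(k-1)}N^2+O_k(N^{2-c(k)}).$$

**Theorem 3.** For every $\gamma>0$ there is $c>0$ such that the following holds for large $N$. Let $\nu$ be supported on the prime powers up to $N$, with $0\le\nu\le\log N$ and $\sum_n\nu(n)\ge\gamma N$. Then
$$\Big|\sum_n\nu(n)e(n\theta)\Big|\ge c\sqrt{N\log N}$$
on a subset of $[0,1]$ of measure at least $c$. In particular, for each fixed $0<s\le2$,
$$\|S\|_s\asymp\sqrt{N\log N},\qquad\Big\|\sum_{p\le N}e(p\theta)\Big\|_s\asymp\sqrt{N/\log N}.$$

This proves Vaughan's lower bound conjecture. Together with [GT06, (1.1)], it gives the order of magnitude of every positive moment of the exponential sum over primes. We do not obtain Vaughan's conjectured asymptotic formula.

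All three theorems rest on the following inequality. Here $*$ is Dirichlet convolution.

**Theorem 4.** Let $k\ge2$ and $A_k=2^{1+2^{k-1}}$. There is $c=c(k)>0$ with the following property. Let $M\ge1$, $Y\ge M^{A_k}$ and $N=MY$. If $\alpha,\beta$ are $1$-bounded and supported on $(M,2M]$ and $[Y]$ respectively, then
$$\|\alpha*\beta\|_{k+1,N}\ll_{k,\varepsilon}N^\varepsilon\big(\|\beta\|_{k,Y}+M^{-1}\big)^c.$$

The proofs use no nilsequences, no inverse theorem for the higher Gowers norms, and no form of Szemerédi's theorem. The exponents are small and are not optimized.

**Sources of ideas.** Degree lowering, and the Cauchy–Schwarz argument adapted in Step 2 below, come from Peluse and Prendiville [P, PP]. Obtaining Diophantine information from cycles of frequency relations is reminiscent of Matomäki, Radziwiłł and Tao [MRT]. Lemma 8 expands sieve weights in Ramanujan sums, as in [GT06]. The test function in §6 develops Vaughan's use of Ramanujan sums in [V], taking the denominators beyond $\sqrt N$.

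## 2. Notation and standard facts

Arithmetic functions vanish on $n\le0$. We write $\hat f(\theta)=\sum_xf(x)e(\theta x)$, $\mathcal C$ for complex conjugation, $\|\xi\|$ for the distance from $\xi$ to $\mathbb Z$, and $u\circ v$ for the coordinatewise product of vectors. Implied constants may depend on $k$, on the dimension and number of the forms, and on $\varepsilon$. The arbitrarily small number $\varepsilon>0$ may change from line to line. We use the divisor bound freely.

The following facts are standard; see [GT10, Appendices A and B]. For $k\ge2$, $\|\cdot\|_{U^k}$ is a norm, invariant under translation and under multiplication by $e(\theta x)$. Fourier expansion of $1_I$ therefore gives, for any finite interval $I$,
$$\|f1_I\|_{U^k}\ll\log(2+|I|)\,\|f\|_{U^k}.\tag{1}$$
We have
$$\|f\|_{U^{s+1}}^{2^{s+1}}=\sum_{h\in\mathbb Z^s}\Big|\sum_x\Delta_hf(x)\Big|^2,\qquad\|f\|_{U^{s+2}}^{2^{s+2}}=\sum_{h\in\mathbb Z^s}\int_0^1|\widehat{\Delta_hf}|^4.\tag{2}$$
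The Gowers–Cauchy–Schwarz inequality is
$$\Big|\sum_{x,h}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f_\omega(x+\omega\cdot h)\Big|\le\prod_\omega\|f_\omega\|_{U^k}.\tag{3}$$
Let $I$ be a finite set, and let $b_1,\dots,b_s$ be $1$-bounded functions on $I^s$, with $b_i$ independent of the $i$th coordinate. The box inequality is
$$\Big|\mathbb E_{u\in I^s}F(u)\prod_ib_i(u)\Big|^{2^s}\le\mathbb E_{u^0,u^1\in I^s}\prod_{\omega\in\{0,1\}^s}\mathcal C^{s-|\omega|}F(u^\omega),\tag{4}$$
where $u^\omega=(u_1^{\omega_1},\dots,u_s^{\omega_s})$. In particular, the right side is nonnegative.

Finally, if $K\subset[-N,N]^d$ is convex and $1\le H\le N$, the $O(H)$-neighbourhood of $\partial K$ has volume, and number of lattice points, $O(HN^{d-1})$.

## 3. Gowers norms of Dirichlet convolutions

We first show that convolution preserves uniformity.

**Lemma 5.** Let $k\ge2$, $M\ge1/2$, $Y\ge1$ and $N=MY\ge1$. If $\alpha,\beta$ are $1$-bounded and supported on $(M,2M]$ and $[Y]$, then
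$$\|\alpha*\beta\|_{k,N}\ll N^\varepsilon\|\beta\|_{k,Y}^{1/2^k}.$$

*Proof.* Let $f=\alpha*\beta$. In $\|f\|_{U^k}^{2^k}$, expand the factor $f(x)$ as a convolution. Write $x=my$ and $h=r+mu$, with $r\in\{0,\dots,m-1\}^k$. This gives
$$\|f\|_{U^k}^{2^k}=\sum_m\alpha(m)\sum_r\sum_{y,u}\beta(y)\prod_{\omega\ne0}\mathcal C^{|\omega|}f\big(m(y+\omega\cdot u)+\omega\cdot r\big).$$
Each function $y\mapsto f(my+\omega\cdot r)$ is $O(N^\varepsilon)$ and is supported on an interval of length $O(Y)$. By (3), the sum over $y,u$ is $O(N^\varepsilon Y^{k+1}\|\beta\|_{k,Y})$. There are $O(M^{k+1})$ pairs $(m,r)$. ∎

**Lemma 6.** Let $P\in\mathbb Z[x_1,\dots,x_n]$ be homogeneous of degree $d\ge1$, with $P(\mathbf 1)\ne0$, where $\mathbf 1=(1,\dots,1)$. There is $C=C(P)$ such that the following holds. Let $0<\eta\le1/2$, $M\ge\eta^{-C}$ and $Y\ge M^{2d+1}$. Suppose that
$$\|P(x)\xi\|\le\eta^{-1}M^d/Y$$
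for at least $\eta M^n$ integer points $x\in[-2M,2M]^n$. Then $\|q\xi\|\le\eta^{-C}/Y$ for some integer $1\le q\le\eta^{-C}$.

*Proof.* Let $\mathcal X$ be the given set of points, and put $H=\lceil(d+1)6^n/\eta\rceil$. We have $H\le M$ if $C$ is large.

Let $1\le\ell\le M/H$ be an integer. By averaging over the at most $(6M)^n$ integer points $x\in[-3M,2M]^n$, we find $x$ and integers $1\le j_0<\dots<j_d\le H$ such that each $x+j_i\ell\mathbf 1$ lies in $\mathcal X$. The polynomial $j\mapsto P(x+j\ell\mathbf 1)$ has leading coefficient $\ell^dP(\mathbf 1)$. Lagrange interpolation gives
$$\ell^dP(\mathbf 1)=\sum_{i=0}^d\frac{P(x+j_i\ell\mathbf 1)}{\prod_{i'\ne i}(j_i-j_{i'})}.\tag{5}$$

First take $\ell=1$ and multiply (5) by $\prod_{i<i'}(j_{i'}-j_i)$. We obtain a positive integer $q\le\eta^{-O(1)}$ which is an integer combination of $d+1$ values of $P$ on $\mathcal X$, with coefficients of size at most $\eta^{-O(1)}$. Hence $q\xi\equiv\theta\pmod1$ for a real $\theta$ with $|\theta|\le\eta^{-O(1)}M^d/Y$.

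Next take $\ell=\lfloor M/H\rfloor$. Then (5) provides $x'\in\mathcal X$ with $|P(x')|\ge\eta^{O(1)}M^d$. If $C$ is large, then $|P(x')\theta|\le\eta^{-O(1)}M^{2d}/Y<1/2$. Therefore
$$|P(x')\theta|=\|qP(x')\xi\|\le q\eta^{-1}M^d/Y,$$
and so $|\theta|\le\eta^{-O(1)}/Y$. ∎

### Proof of Theorem 4

Put $s=k-1\ge1$, $\Omega=\{0,1\}^s$ and $f=\alpha*\beta$. After dividing $\alpha$ by $\max(1,\|f\|_\infty)\ll N^\varepsilon$, we may assume that $f$ is $1$-bounded. It is supported on $[2N]$, so $\|f\|_{s+2,N}\ll1$.

It suffices to prove the following, for a large constant $C=C(s)$: if $0<\delta\le1/2$, $\|f\|_{s+2,N}\ge\delta$ and $M\ge\delta^{-C}$, then $\|\beta\|_{s+1,Y}\ge\delta^{O(1)}$.

In this proof, $U\gtrsim V$ and $V\lesssim U$ both mean $U\ge\delta^{O_s(1)}V$, with exponent independent of $C$.

**Step 1: choosing frequencies.** By Parseval's identity, $\int|\widehat{\Delta_hf}|^4\le(2N)^2\|\widehat{\Delta_hf}\|_\infty$. So by (2) there are a function $\phi:\mathbb Z^s\to\mathbb R/\mathbb Z$ and unimodular numbers $c(h)$ with
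$$\sum_{h\in\mathbb Z^s}c(h)\sum_x\Delta_hf(x)e(\phi(h)x)\gtrsim N^{s+1}.\tag{6}$$

**Step 2: Cauchy–Schwarz inside residue classes.** In $\Delta_hf(x)$, expand only the factor $f(x+h_1+\dots+h_s)$ as a convolution. For each $m\in(M,2M]$, the terms with $m\mid x+\sum h_i$ are parametrized by
$$h=r+mu,\qquad x=my-\sum_ir_i,\qquad r\in\{0,\dots,m-1\}^s.$$
In every nonzero term, $y$ and all the $u_i$ lie in $I=\mathbb Z\cap[-3Y,3Y]$.

Fix $m,r,y$, which fixes $x$. Each of the other $2^s-1$ factors of $\Delta_hf(x)$ is $1$-bounded and independent of some $u_i$. We may therefore apply (4) to
$$F_{m,r,y}(u)=\beta\Big(y+\sum_iu_i\Big)\,c(r+mu)\,e\Big(\phi(r+mu)\Big(my-\sum_ir_i\Big)\Big).$$
There are $O(M^{s+1}Y)$ triples $(m,r,y)$. Thus (6), (4) and Hölder's inequality give
$$\sum_{m,r}\sum_{y\in I}\ \sum_{u^0,u^1\in I^s}\prod_{\omega\in\Omega}\mathcal C^{s-|\omega|}F_{m,r,y}(u^\omega)\gtrsim M^{s+1}Y^{2s+1}.$$
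The sum over $u^0,u^1$ is nonnegative for every $y$, so we may extend the sum over $y$ to $\mathbb Z$.

Now put $h=r+mu^0$ and $t=u^1-u^0$, and define
$$\Phi_t(m,h)=\sum_{\omega\in\Omega}(-1)^{s-|\omega|}\phi(h+m\,\omega\circ t)\in\mathbb R/\mathbb Z.$$
The product over $\omega$ equals $\Delta_t\beta(y+\sum u_i^0)\,e(ym\Phi_t(m,h))$, times a unimodular number independent of $y$. For fixed $m$, the map $(r,u^0,u^1)\mapsto(h,t)$ is injective. Summing over $y$ first, we conclude that
$$\sum_{|t|_\infty\le Y}\ \sum_{M<m\le2M}\ \sum_{|h|_\infty\le8N}\big|\widehat{\Delta_t\beta}\big(m\Phi_t(m,h)\big)\big|\gtrsim MN^sY^{s+1}.\tag{7}$$

**Step 3: fixing one frequency for each $t$.** Each term of (7) is at most $Y$. So there are $\eta\gtrsim1$ and a set $\mathcal T$ of $\gtrsim Y^s$ vectors $t$ such that, for each $t\in\mathcal T$, there are $\gtrsim MN^s$ pairs $(m,h)$ whose term is at least $\eta Y$.

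The function $\Delta_t\beta$ is $1$-bounded and supported on $[Y]$. By the large sieve inequality, a $1/Y$-separated subset of $\{\xi:|\widehat{\Delta_t\beta}(\xi)|\ge\eta Y\}$ has $O(\eta^{-2})$ elements. Take a maximal such subset and apply the pigeonhole principle. For each $t\in\mathcal T$ we obtain a frequency $\xi_t$, and a set $\mathcal G_t$ of $\gtrsim MN^s$ pairs in the range of (7), such that
$$|\widehat{\Delta_t\beta}(\xi_t)|\ge\eta Y,\qquad\|m\Phi_t(m,h)-\xi_t\|\le1/Y\quad\text{for }(m,h)\in\mathcal G_t.\tag{8}$$

**Step 4: eliminating $\phi$.** Fix $t\in\mathcal T$ and put $J=|\Omega|=2^s$. For $\omega\in\Omega$ let
$$v_\omega=(1,-\omega\circ t)\in\mathbb Z\times\mathbb Z^s.$$
Translating $(m,h)$ by a multiple of $v_\omega$ leaves $h+m\,\omega\circ t$ unchanged. It therefore leaves the $\omega$-term of $\Phi_t(m,h)$ unchanged.

We have
$$\sum_{z\in\mathbb Z^{1+s}}\mathbb E_{a\in[M]^\Omega}1_{\mathcal G_t}\Big(z+\sum_\omega a_\omega v_\omega\Big)=|\mathcal G_t|\gtrsim MN^s.$$
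Since $M|t|_\infty\le N$, only $O(MN^s)$ points $z$ contribute. Apply (4) in the $J$ variables $a_\omega$, and then Hölder's inequality in $z$. This gives $\gtrsim M^{2J+1}N^s$ triples $(z,a^0,a^1)$ for which $z+\sum_\omega a_\omega^{\sigma_\omega}v_\omega\in\mathcal G_t$ for all $\sigma\in\{0,1\}^\Omega$.

Set $(m,h)=z+\sum a^0_\omega v_\omega$ and $a=a^1-a^0$. Each triple $(m,h,a)$ arises at most $M^J$ times. Hence there are $\gtrsim M^{J+1}N^s$ triples $(m,h,a)$, with $|a|_\infty\le M$, such that
$$(m_\sigma,h_\sigma):=(m,h)+\sum_\omega\sigma_\omega a_\omega v_\omega\in\mathcal G_t\quad\text{for all }\sigma\in\{0,1\}^\Omega.$$
Here $m_\sigma=m+\sigma\cdot a$. The $\omega$-term of $\Phi_t(m_\sigma,h_\sigma)$ does not depend on $\sigma_\omega$, so
$$\sum_\sigma(-1)^{|\sigma|}\Phi_t(m_\sigma,h_\sigma)=0\quad\text{in }\mathbb R/\mathbb Z.$$
Multiply this identity by the integer $\prod_\sigma m_\sigma$ and use (8). With $d=2^J-1$, we get
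$$\|P(m,a)\xi_t\|\ll M^d/Y,\qquad P(m,a):=\sum_\sigma(-1)^{|\sigma|}\prod_{\sigma'\ne\sigma}(m+\sigma'\cdot a).\tag{9}$$
As $h$ takes $O(N^s)$ values, (9) holds for $\gtrsim M^{J+1}$ integer points $(m,a)\in[-2M,2M]^{J+1}$.

**Step 5: $\xi_t$ lies on a major arc.** The polynomial $P$ depends only on $s$ and is homogeneous of degree $d$. Moreover $P(\mathbf 1)>0$, because
$$\frac{P(\mathbf 1)}{\prod_\sigma(1+|\sigma|)}=\sum_\sigma\frac{(-1)^{|\sigma|}}{1+|\sigma|}=\int_0^1(1-x)^J\,dx.$$
Since $A_k\ge2d+1$ and $M\ge\delta^{-C}$, Lemma 6 applies. For every $t\in\mathcal T$ it gives a positive integer $q\lesssim1$ with $\|q\xi_t\|\lesssim1/Y$.

**Step 6: conclusion.** By Step 5, the frequencies $\xi_t$ are covered by $\lesssim1$ arcs of length $\eta/(4\pi Y)$. One arc contains $\xi_t$ for $\gtrsim Y^s$ values of $t$. Let $\xi$ be a point of that arc. The derivative of $\widehat{\Delta_t\beta}$ is bounded by $2\pi Y^2$, so (8) gives $|\widehat{\Delta_t\beta}(\xi)|\ge\eta Y/2$ for these $t$. Hence
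$$Y^{s+2}\lesssim\sum_{t\in\mathbb Z^s}|\widehat{\Delta_t\beta}(\xi)|^2=\sum_{t\in\mathbb Z^s}\sum_{y,u\in\mathbb Z}\Delta_u\Delta_t\beta(y)\,e(\xi u).$$
Write $e(\xi u)=e(\xi(y+u))e(-\xi y)$, and absorb these two factors into the copies of $\beta$ at $y+u$ and $y$. By (3) and modulation invariance, the last sum is at most $\|\beta\|_{U^{s+1}}^{2^{s+1}}$. Thus $\|\beta\|_{s+1,Y}\gtrsim1$. ∎

## 4. Two counting lemmas

In this section $d,t\ge2$, $L,N\ge1$, and $K\subset[-N,N]^d$ is convex. The affine forms $\psi_1,\dots,\psi_t:\mathbb Z^d\to\mathbb Z$ have linear parts $\dot\psi_i$ with coefficients bounded by $L$.

The first lemma is the generalized von Neumann theorem, with explicit dependence on $L$.

**Lemma 7.** Suppose that $\dot\psi_1,\dot\psi_i$ are linearly independent for each $i\ge2$. If $f_1,\dots,f_t$ are $1$-bounded and $f_1$ is finitely supported, then
$$\sum_{n\in K\cap\mathbb Z^d}\prod_if_i(\psi_i(n))\ll LN^d\big(\|f_1\|_{t,N}^{1/2}+N^{-1}\big).$$

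*Proof.* Put $s=t-1$, $u=\|f_1\|_{t,N}$ and $H=\lceil N\sqrt u\rceil$. We may assume that $0<u\le1$ and $LH\le N$, since otherwise the bound is trivial.

For each $i\ge2$, a nonzero $2\times2$ minor of $\dot\psi_1,\dot\psi_i$ provides $v_i\in\mathbb Z^d$ with $|v_i|_\infty\le L$, $\dot\psi_i(v_i)=0$ and $b_i:=\dot\psi_1(v_i)\ne0$. Replace $n$ in the summand by $n+\sum_{i\ge2}a_iv_i$, and average over $a\in[H]^s$. This changes the sum by $O(LHN^{d-1})$, which is acceptable.

For $i\ge2$, the $i$th factor is independent of $a_i$. By (4), the average over $a$ has modulus at most $B(\psi_1(n))^{1/2^s}$, where
$$B(x)=\mathbb E_{a^0,a^1\in[H]^s}\,\Delta_{(a^1-a^0)\circ b}f_1(x+a^0\cdot b)\ge0.$$
By Cauchy–Schwarz and (2),
$$\sum_xB(x)\le H^{-s}\sum_{|g|_\infty<H}\Big|\sum_x\Delta_{g\circ b}f_1(x)\Big|\ll H^{-s/2}\|f_1\|_{U^{s+1}}^{2^s}=N(N/H)^{s/2}u^{2^s}.$$
The form $\psi_1$ takes each value $O(N^{d-1})$ times on $K\cap\mathbb Z^d$. By Hölder's inequality, the averaged sum is
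$$\ll N^d(N/H)^{s/2^{s+1}}u\le N^d\sqrt u.\qquad∎$$

Put $D_R(n)=\sum_{j\mid n,\ j\le R}\mu(j)$.

**Lemma 8.** Suppose that the $\dot\psi_i$ are pairwise linearly independent and that every $\psi_i$ is positive on $K$. Let $R\ge2$, $R^t\le N$ and $\kappa=\min(c_0,1/(4t))$. Then
$$\sum_{n\in K\cap\mathbb Z^d}\prod_iD_R(\psi_i(n))\ll\mathcal E,\qquad\sum_{n\in K\cap\mathbb Z^d}\prod_i\Lambda_R(\psi_i(n))=\operatorname{vol}(K)\prod_p\beta_p+O(\mathcal E),$$
where $\mathcal E=L^{O(1)}N^dR^{-\kappa}+R^{3t}N^{d-1}$.

*Proof.* In this proof $q$ and the $q_i$ are squarefree. Put $\rho_q(n)=\prod_{p\mid q}(1_{p\mid n}-1/p)$. For squarefree $j$ we have $1_{j\mid n}=\sum_{q\mid j}(q/j)\rho_q(n)$. Thus $D_R$ and $\Lambda_R$ both have the form $\sum_{q\le R}a_q\rho_q$, where respectively
$$a_q=\mu(q)\sum_{\substack{j\le R/q\\(j,q)=1}}\frac{\mu(j)}j,\qquad a_q=\mu(q)\sum_{\substack{j\le R/q\\(j,q)=1}}\frac{\mu(j)}j\log\frac{R}{qj}.$$
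Put $a_q^*=0$ in the first case and $a_q^*=\mu(q)q/\varphi(q)$ in the second. We claim that, for all squarefree $q$,
$$a_q-a_q^*\ll q^{2\kappa}R^{-\kappa},\qquad |a_q|+|a_q^*|\ll q^{2\kappa}.\tag{10}$$

Since $a_q^*\ll q^\kappa$, it suffices to prove the first bound for $q\le R$. The function $\mu(j)1_{(j,q)=1}$ is the convolution of $\mu$ with the indicator of the integers composed of primes dividing $q$. So (H) at $\theta=0$ gives
$$\sum_{j\le x,\ (j,q)=1}\mu(j)\ll x^{1-c_0}\prod_{p\mid q}(1-p^{c_0-1})^{-1}\ll q^\kappa x^{1-c_0}.$$
Hence $\sum_{(j,q)=1}\mu(j)j^{-s}$ converges for $\Re s>1-c_0$, and equals $\zeta(s)^{-1}\prod_{p\mid q}(1-p^{-s})^{-1}$ there. At $s=1$ it has value $0$ and derivative $q/\varphi(q)$. Extending the sum defining $a_q$ to all $j$ coprime to $q$ therefore gives $a_q^*$. By partial summation the tail is $O(q^\kappa(R/q)^{-c_0})$. This proves (10).

For $\mathbf q=(q_1,\dots,q_t)$, let $\Gamma(\mathbf q)$ be the mean value of the periodic function $\prod_i\rho_{q_i}(\psi_i(n))$. If all $q_i\le R$, its period is at most $R^t$. Tiling by period cubes shows that the sum to be estimated is
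$$\operatorname{vol}(K)\sum_{\mathbf q}\Gamma(\mathbf q)\prod_ia_{q_i}+O(R^{3t}N^{d-1}).$$
By the Chinese remainder theorem, $\Gamma(\mathbf q)=\prod_p\Gamma_p(\{i:p\mid q_i\})$, where
$$\Gamma_p(I)=\mathbb E_{n\in\mathbb F_p^d}\prod_{i\in I}\rho_p(\psi_i(n)).$$

Choose a nonzero $2\times2$ minor for each pair of linear parts. Let $W\ll L^{O(1)}$ be the absolute value of the product of these minors. If $p\nmid W$, the events $p\mid\psi_i(n)$ have probability $1/p$ and are pairwise independent. So $\Gamma_p(I)=0$ for $|I|=1$, and $\Gamma_p(I)\ll p^{-2}$ for $|I|\ge2$. For every $p$ we have $|\Gamma_p(I)|\le1$. Since $2\kappa t\le1/2$,
$$\sum_{\mathbf q}|\Gamma(\mathbf q)|(q_1\cdots q_t)^{2\kappa}\le\prod_{p\nmid W}\big(1+O(p^{-3/2})\big)\prod_{p\mid W}2^tp^{1/2}\ll L^{O(1)}.$$
By (10), we may replace every $a_{q_i}$ by $a_{q_i}^*$ at a cost of $O(\mathcal E)$. The resulting series is $0$ in the first case. In the second it is $\prod_p\beta_p$, because $1-\frac p{p-1}\rho_p(n)=\frac p{p-1}1_{p\nmid n}$. ∎

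## 5. Proofs of Theorems 1 and 2

### Theorem 1 for $\mu$

We use induction on $k$. For $k=2$, (H) and Parseval's identity give $\|\mu1_{[N]}\|_{U^2}^4\ll N^{3-2c_0}$, as required.

Assume the result for $k$, and let $N$ be large. Put
$$t=2^{k+1},\qquad\lambda=\frac1{A_k+1},\qquad z=N^{\lambda/(3t+1)},\qquad E=1*(\mu1_{(z,\infty)}).$$
Then $E$ is bounded by the divisor function, vanishes on $[z]$, and equals $-D_z(n)$ for $n>1$. Also
$$\mu=\mu1_{[z]}+E*\mu.$$
The first term has $\|\cdot\|_{k+1,N}$-norm $O((z/N)^{(k+2)/t})$, which is acceptable. On $[N]$, the second term equals
$$\sum_ME_M*(\mu1_{[N/M]}),\qquad E_M=E1_{(M,2M]},$$
where $M$ runs over the numbers $2^iz<N$ with $i\ge0$. By (1), it suffices to save a fixed power of $N$ in the $\|\cdot\|_{k+1,N}$-norm of each summand. Normalizing $E_M$ to be $1$-bounded costs only $N^\varepsilon$.

*Case $M\le N^\lambda$.* Here $Y=N/M\ge M^{A_k}$. By Theorem 4 and the induction hypothesis, the norm is
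$$\ll N^\varepsilon\big(N^{-(1-\lambda)c_k}+z^{-1}\big)^c.$$

*Case $M>N^\lambda$.* Here $M>z^{3t+1}$. Apply Lemma 8, with $R=z$, to the $t$ forms $x+\omega\cdot h$, where $\omega\in\{0,1\}^{k+1}$. Take $K\subset[-2M,2M]^{k+2}$ to be the convex set on which all these forms lie in $(M,2M]$. We obtain
$$\|E_M\|_{k+1,2M}^t\ll z^{-\kappa}+z^{3t}/M\ll z^{-\kappa}.$$
Split $\mu1_{[N/M]}$ into $O(\log N)$ pieces supported on intervals $(M',2M']$, with $1/2\le M'<N/M$. Apply Lemma 5 with each piece as $\alpha$ and with $E_M$ as $\beta$. Since $2MM'\le2N$, the norm is $O(N^\varepsilon z^{-\kappa/t^2})$.

Both bounds save a fixed power of $N$. This completes the induction.

### Theorem 1 for $\Lambda$

Let $1\le z\le N$. On $[N]$ we have
$$1*(\mu1_{(z,\infty)})=\sum_M1_{(M,2M]}*(\mu1_{(z,N/M]}),$$
where $M$ runs over the numbers $2^{i-1}<N/z$ with $i\ge0$. By the result for $\mu$ and (1),
$$\|\mu1_{(z,N/M]}\|_{k,N/M}\ll N^\varepsilon z^{-c_k}.$$
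Lemma 5 and (1) now give
$$\big\|\big(1*(\mu1_{(z,\infty)})\big)1_{[N]}\big\|_{k,N}\ll N^\varepsilon z^{-c_k/2^k}.$$

For $n>1$ we have $\Lambda(n)=\sum_{j\mid n}\mu(j)\log(R/j)$. Consequently, for $n\in[N]$,
$$\Lambda(n)-\Lambda_R(n)=-1_{n=1}\log R-\int_R^N\big(1*(\mu1_{(z,\infty)})\big)(n)\,\frac{dz}z.$$
The triangle inequality gives the second assertion of Theorem 1, after decreasing $c_k$. ∎

### Proof of Theorem 2

We may assume that $N$ is large. Replace $K$ by its convex subset on which every $\psi_i$ is positive. The forms then take values in $[X]$, where $X=(d+1)LN$. Put $R=N^{1/(6t)}$.

On $[X]$, both $\Lambda$ and $\Lambda_R$ are $O(N^\varepsilon)$. By Theorem 1,
$$\|(\Lambda-\Lambda_R)1_{[X]}\|_{t,N}\ll LN^\varepsilon R^{-c_t}.$$
Replace $\Lambda$ by $\Lambda_R$ one factor at a time. By Lemma 7, the total error is
$$\ll L^2N^{d+\varepsilon}\big(R^{-c_t/2}+N^{-1}\big).$$
By Lemma 8, the new sum is
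$$\beta_\infty\prod_p\beta_p+O\big(L^{O(1)}N^dR^{-\kappa}+N^{d-1/2}\big).$$
If $c$ is small enough and $L\le N^c$, all the errors are $O(N^{d-c})$. ∎

## 6. Proof of Theorem 3

We may assume that $c_4\le1$ in Theorem 1. Put
$$\delta=c_4/4000,\qquad Q=N^{1/2+\delta},\qquad w(x)=\max(1-2|x|,0).$$
Define the real, $1$-periodic function
$$G(\theta)=\sum_{\sqrt N<q\le Q}\ \sum_{\substack{a\in\mathbb Z\\(a,q)=1}}g_{q,a}(\theta),\qquad g_{q,a}(\theta)=\mu(q)\frac{\sqrt N}q\,w\big(N(\theta-a/q)\big).$$

For $Y\ge\sqrt N$, reduced fractions with $Y<q\le2Y$ are $1/(4Y^2)$-separated. So $O(Y^2/N)$ of them lie within $1/(2N)$ of a given $\theta$. Summing over dyadic $Y$ gives the pointwise bounds
$$\sum_{q,a}g_{q,a}(\theta)^2\ll\log N,\qquad|G(\theta)|\ll N^{2\delta}.\tag{11}$$

The next proposition says that the fourth moment of $G$ is as small as it would be if the signs $\mu(q)$ were random.

**Proposition 9.** $\displaystyle\int_0^1G^4\ll(\log N)^2$.

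*Proof.* **Farey coordinates.** Let $X=\lfloor\sqrt N\rfloor$. Consecutive Farey fractions $b/r<b'/r'$ of order $X$ in $[0,1]$ satisfy $b'r-br'=1$. They correspond bijectively to coprime pairs $(r,r')$ with $1\le r,r'\le X<r+r'$. Parametrize the interval between them by
$$\theta=\frac br+\frac\tau{rr'},\qquad0\le\tau\le1.$$

Put $T=N^{8\delta}$. Given $r<\sqrt N/T$, there are at most $r$ choices of $r'$, and each interval has length at most $2/(rX)$. The same holds with $r$ and $r'$ exchanged. So the intervals with $\min(r,r')<\sqrt N/T$ have total length $O(1/T)$. By (11), they contribute $O(1)$ to $\int G^4$.

On the remaining intervals, $\rho=r/\sqrt N$ and $\rho'=r'/\sqrt N$ lie in $[1/T,1]$. Each primitive vector $(q,a)$ is uniquely $x(r,b)+y(r',b')$, with $v=(x,y)\in\mathbb Z^2$ primitive. Put
$$\sigma_v=x\rho+y\rho',\qquad\zeta_v=\frac{x\tau}{\rho'}-\frac{y(1-\tau)}\rho.$$
Since $r\theta-b=\tau/r'$ and $r'\theta-b'=-(1-\tau)/r$, we have
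$$q=xr+yr'=\sqrt N\,\sigma_v,\qquad g_{q,a}(\theta)=\mu(xr+yr')\,\sigma_v^{-1}w(\zeta_v/\sigma_v).$$

A nonzero term of $G$ has $1<\sigma_v\le T$ and $|\zeta_v|\le T$. The linear map $v\mapsto(\sigma_v,\zeta_v)$ has determinant $-1$ and entries bounded by $T$. Hence $|v|_\infty\le2T^2$. We may therefore expand $G^4$ as a sum over $O(T^{16})$ quadruples $(v_1,\dots,v_4)$ of primitive vectors, in a range independent of $r,r',\tau$.

**Paired quadruples.** At each $\theta$, the quadruples in which no vector occurs exactly once contribute at most $3(\sum g_{q,a}(\theta)^2)^2$. By (11), this is $O((\log N)^2)$.

**Other quadruples.** Fix $\tau$ and a quadruple in which some vector, say $v_1$, occurs exactly once. Since $d\theta=d\tau/(N\rho\rho')$, we must bound
$$\Sigma=\frac1N\sum_{\substack{(r,r')\in K\cap\mathbb Z^2\\ \gcd(r,r')=1}}F(\rho,\rho')\prod_{i=1}^4\mu\big(v_i\cdot(r,r')\big),\qquad F=\frac1{\rho\rho'}\prod_{i=1}^4\frac{w(\zeta_{v_i}/\sigma_{v_i})}{\sigma_{v_i}}.$$
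Here $K$ is the convex set defined by
$$\sqrt N/T\le r,r'\le X<r+r',\qquad\sqrt N<v_i\cdot(r,r')\le Q\quad(1\le i\le4).$$
We may assume that $K$ is nonempty, so no $v_i$ equals $-v_1$. As the vectors are primitive, $v_1$ and $v_i$ are then linearly independent for $i=2,3,4$.

On $N^{-1/2}K$ we have $\sigma_{v_i}\ge1$ and $\rho,\rho'\ge1/T$. It follows that $F$ is bounded by $T^2$ and has Lipschitz constant $O(T^7)$ there.

Let $D=\lceil N^{c_4/20}\rceil$, and partition $[0,\sqrt N]^2$ into $D^2$ equal squares. Replacing $F$ by a constant on the intersection of $K$ with each square changes $\Sigma$ by $O(T^7/D)$. Next write
$$1_{\gcd(r,r')=1}=\sum_{j\mid r,\ j\mid r'}\mu(j).$$
At most $N/j^2$ pairs $(r,r')$ are divisible by $j$, so the terms with $j>D$ contribute $O(T^2/D)$.

For each square and each $j\le D$, substitute $(r,r')=jn$. Apply Lemma 7 at scale $\sqrt N$, with the four forms $jv_i\cdot n$, with $L=2T^2D$, and with every $f_i=\mu1_{[Q]}$. By Theorem 1,
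$$\|\mu1_{[Q]}\|_{4,\sqrt N}\ll TN^{-c_4/2}.$$
So each of these $D^3$ sums of products of four Möbius values is $O(T^3DN^{1-c_4/4})$. Altogether,
$$\Sigma\ll T^7/D+T^5D^4N^{-c_4/4}\ll T^7N^{-c_4/20}.$$
Integrating over $\tau$ and summing over the quadruples gives $O(T^{23}N^{-c_4/20})$. This is $O(1)$, because $184\delta<c_4/20$. ∎

**Completion of the proof.** Let $S_\nu(\theta)=\sum_n\nu(n)e(n\theta)$, and let $c_q(n)$ denote Ramanujan's sum. Put
$$\tilde w(y)=\int_{\mathbb R}w(x)e(xy)\,dx=\frac12\Big(\frac{\sin(\pi y/2)}{\pi y/2}\Big)^2.$$
This lies in $[2/\pi^2,1/2]$ for $0\le y\le1$. Unfolding the sum over $a$ gives
$$\int_0^1S_\nu G=\frac1{\sqrt N}\sum_n\nu(n)\tilde w(n/N)\sum_{\sqrt N<q\le Q}\frac{\mu(q)c_q(n)}q.$$

If $n$ is a power of the prime $p$, then $\mu(q)c_q(n)=\mu^2(q)(1-p1_{p\mid q})$. The term $p1_{p\mid q}$ occurs only for $p\le Q$, and contributes $O(N^{-1/2}Q\log^3N)$ in total. Also $\sum_{\sqrt N<q\le Q}\mu^2(q)/q\gg\log N$. Hence, for large $N$,
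$$\int_0^1S_\nu G\gg\gamma\sqrt N\log N.\tag{12}$$

Let $\mathcal B=\{\theta\in[0,1]:|S_\nu(\theta)|\ge c\sqrt{N\log N}\}$. By Parseval's identity and Chebyshev's bound, $\|S_\nu\|_2\ll\sqrt{N\log N}$. Hölder's inequality and Proposition 9 give
$$\Big|\int_0^1S_\nu G\Big|\le\Big(c\sqrt{N\log N}+|\mathcal B|^{1/4}\|S_\nu\|_2\Big)\|G\|_4\ll\big(c+|\mathcal B|^{1/4}\big)\sqrt N\log N.$$
If $c$ is at most a sufficiently small multiple of $\gamma$, comparison with (12) gives $|\mathcal B|\gg\gamma^4$. This proves the first assertion.

Taking $\nu=\Lambda1_{[N]}$, and then $\nu$ equal to $\log N$ times the indicator of the primes up to $N$, gives the lower bounds for the $L^s$ norms. The upper bounds follow from Hölder's inequality and Parseval's identity. ∎
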